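\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Distinct dot products and optimal expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every set of $N$ points in the plane determines $N^{1-o(1)}$
distinct dot products, even from a single point of the set. The best previous
exponent was $199/295$. The result extends to every nondegenerate bilinear form
in the plane over any field of characteristic zero. It implies
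$|(A-A)^{(k)}|\ge |A|^{k-o(1)}$ for every fixed $k$; the case $k=3$ is a
conjecture of Balog and Roche-Newton. It also implies that $A(A+A)$ and $AA+AA$
have size at least $|A|^{2-o(1)}$. All these exponents are optimal.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Previous results}
Guth and Katz \cite{GK} proved that $N$ points in $\R^2$ determine
$\gg N/\log N$ distances. The corresponding problem for dot products has
remained open. The Szemer\'edi--Trotter theorem gives $\gg N^{2/3}$ values.
Hanson, Roche-Newton and Senger \cite{HRS} first improved this exponent, and the
record, due to Lu \cite{Lu}, is $2/3+7/885=199/295$. For the \emph{pinned}
quantity $\max_{p\in P}|p\cdot P|$ the known lower bound is $\gg N^{2/3}$. Lu
shows that it can be $O(N/\sqrt{\log N})$ and asks whether it can be
$O(N^{1-c})$. For the determinant form, Iosevich, Roche-Newton and Rudnev
\cite{IRR} obtained the unpinned exponent $96/137$ (see also \cite{Ru}).

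Several expander problems are closely related. Write $X^{(k)}$ for the $k$-fold
product set of $X$. Balog and Roche-Newton \cite{BR} conjectured that
\begin{equation}\label{eq:BR}
 |(A-A)(A-A)(A-A)|\gg_\eps |A|^{3-\eps}\qquad(A\subset\R).
\end{equation}
Balog, Roche-Newton and Zhelezov \cite{BRZ} obtained the exponent $2+5/38$. They
also conjectured that the exponent for $(A-A)^{(k)}$ tends to infinity with $k$.
Qualitative statements of this last kind are now accessible through the weak
polynomial Freiman--Ruzsa theorem (see \cite{HMS}), but that method does not
approach the exponent $k$. For $A(A\pm A)$ the known exponents are slightly
above $3/2$ \cite{MRS,Sh}, and for $AA\pm AA$ they are about $1.6$ \cite{RS,Yao}.

The expected exponents in such problems can be wrong. The sum-product conjecture
is false over $\R$ \cite{BSSZ}, and $A(A+1)$ and $AA+A$ can both have size
$O(|A|^{2-c})$ \cite{RSW}.

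\subsection{New results}
Let $\F$ be a field of characteristic zero, and put
\[
 L(N)=\exp\bigl(C_0(\log 2N)^{4/5}\bigr)=N^{o(1)},
\]
where $C_0$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:main}
Let $\omega$ be a nondegenerate bilinear form on $\F^2$. Let $P,Q\subset\F^2$
have $N$ points each, and suppose that $\omega$ is not identically zero on
$P\times Q$. Then
\[
 \max\Bigl\{\max_{p\in P}|\omega(p,Q)|,\ \max_{q\in Q}|\omega(P,q)|\Bigr\}
 \ge \frac N{L(N)}.
\]
\end{theorem}

\begin{corollary}\label{cor:dot}
Every set $P\subset\R^2$ of $N$ points contains a point $p$ with
$|p\cdot P|\ge N/L(N)$. More precisely, for every $R\ge1$, at most $R\,L(N)$
points $p\in P$ satisfy $|p\cdot P|\le R$.
\end{corollary}

\begin{proof}
Let $P'$ be the set of these points. If $P'\subset\{0\}$ there is nothing to
prove. Otherwise Theorem~\ref{thm:main}, applied to $(P',P')$, gives
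$R\ge |P'|/L(N)$. For the first claim take $R=\max_p|p\cdot P|$.
\end{proof}

In the same way, $N$ points not all on a line through the origin determine
$N^{1-o(1)}$ areas of triangles with a vertex at the origin.

\begin{corollary}\label{cor:shift}
Let $A,B\subset\F$ with $|A|=|B|=n\ge2$, and let $X\subset\F\setminus\{0\}$ be
finite and nonempty. Then one of the sets $(a+B)X$, $(A+b)X$, with $a\in A$,
$b\in B$, has at least $n|X|/L(n|X|)$ elements. In particular so does $(A+B)X$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\omega=\det$ to
$P=\{(x,xa):x\in X,\ a\in A\}$ and $Q=\{(y,-yb):y\in X,\ b\in B\}$. The
determinants are $-xy(a+b)$.
\end{proof}

\begin{corollary}\label{cor:exp}
Let $A,B\subset\F$ with $|A|=|B|=n\ge2$. For every fixed $k\ge1$,
\[
 |(A+B)^{(k)}|\ge n^k\exp\bigl(-O_k((\log n)^{4/5})\bigr).
\]
In particular \eqref{eq:BR} holds. Moreover, for either sign,
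\[
 |AA\pm AA|\ge |A(A\pm A)|\ge n^{2-o(1)},\qquad
 \Bigl|\frac{AA+AA}{A+A}\Bigr|\ge n^{3-o(1)}.
\]
Finally, every finite set $Y\supset A+B$ satisfies $|YY|\ge n|Y|^{1-o(1)}$.
\end{corollary}

\begin{proof}
Each bound follows from Corollary~\ref{cor:shift}. For the first, use induction
with $X=(A+B)^{(k-1)}\setminus\{0\}$, noting that $n|X|\le n^{2k}$. For the
second take $B=\pm A$ and $X=A\setminus\{0\}$. For the third take $B=A$, and let
$X$ consist of the reciprocals of the nonzero elements of $A(A+A)$. For the last
take $X=Y\setminus\{0\}$.
\end{proof}

The integer grid and $A=B=\{1,\dots,n\}$ show that the exponents $1$, $k$, $2$
and $3$ are optimal. Corollary~\ref{cor:exp} gives Conjecture~3.1 of \cite{BRZ}
with any $k>l$, and Conjecture~3.2 with any $\delta<\epsilon$. We do not
determine whether $L(N)$ can be replaced by a power of $\log N$.

\subsection{Method and credit}
The strategy comes from OpenAI's proof of the weak pinned distance theorem
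\cite{OAI}. We borrow three ideas from it. First, in a number field, the product
formula expresses the total closeness of two points, summed over all places, in
the form $S(x)+S(y)$. Second, this identity forces large fibres to be
equidistributed, provided that small cells are negligible. Third, small cells
can be controlled by passing to an extremal configuration. No result of
\cite{OAI} is used.

For distances, the fibre equation relates two closeness functions, and the
argument of \cite{OAI} uses each to control the other. For a bilinear form there
is only one closeness function. The other term in the fibre equation is the
length $\log\|x\|_v$, which is a priori arbitrary. Our main new step is to
extremize a concave function of the fibre sizes. This yields an isoperimetric
inequality (Lemma~\ref{lem:ext}) that controls the lengths at every place at
once (Lemma~\ref{lem:spread}), and hence controls the small cells
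(Lemma~\ref{lem:small}). Comparing the fibres of two pins then shows that
logarithmic cross-ratios are impossibly small at some place.

Implied constants in $\ll$ and $O(\cdot)$ are absolute from now on. In
particular they do not depend on the number field or on the parameter $\kappa$
below. We write $t_+=\max(t,0)$ and $t_-=\max(-t,0)$.

\section{Extremal pairs}

Call a pair $(P,Q)$ of nonempty finite sets of vectors \emph{admissible} if
$\det(p,q)\ne0$ for all $p\in P$ and $q\in Q$. We call $P$ and $Q$ the two
\emph{sides}. An \emph{arc} is an ordered pair $(a,x)$ of points on opposite
sides. Its \emph{fibre}, with \emph{pin} $a$, is
\[
 F(a,x)=\{x'\text{ on the same side as }x:\ \det(a,x')=\det(a,x)\}.
\]
Fibres with different pins are counted separately. Since $\det(a,x)\neq0$,
distinct points of a fibre are never parallel. Define
\[
 \Psi(P,Q)=\sum_{\text{fibres }F}|F|^{4/5}
 =\sum_{\text{arcs }(a,x)}|F(a,x)|^{-1/5},\qquad
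 \psi(P,Q)=\frac{\Psi(P,Q)}{|P||Q|},
\]
and put $\Psi=0$ if a side is empty. Call $(P,Q)$ \emph{$\kappa$-extremal} if
\begin{equation}\label{eq:ext}
 \Psi(P',Q')\ge\Psi(P,Q)\Bigl(\frac{|P'||Q'|}{|P||Q|}\Bigr)^{1-\kappa}
 \qquad\text{for all }P'\subset P,\ Q'\subset Q.
\end{equation}

\begin{proposition}\label{prop:key}
There is an absolute constant $C_1$ such that, for $0<\kappa\le1/10$, every
$\kappa$-extremal admissible pair over a number field has
$\psi(P,Q)\ge\exp(-C_1\kappa^{-4})$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:key}]
We may assume that $N$ is large and, after a linear change of $Q$, that
$\omega=\det$. Suppose that a line through the origin contains at least $N/10$
points of one set, say $P$. If some $q\in Q$ is off this line, then
$|\det(P,q)|\ge N/10$. Otherwise $Q$ lies on the line, some $p\in P$ does not,
and $|\det(p,Q)|=N$. So assume there is no such line.

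Delete the origin. List the occupied lines through the origin, stopping as soon
as the listed lines contain at least $N/4$ points of one set. The unlisted lines
then contain at least $N/4$ points of the other. This gives an admissible pair
with $\lceil N/4\rceil$ points on each side. It therefore suffices to treat
admissible pairs.

Consider the $\Q$-algebra generated by the coordinates of the points, the
inverses of all nonzero differences of coordinates, and the inverses of all
$\det(p,q)$. By the Nullstellensatz it has a homomorphism to a number field.
This keeps the points distinct and the pair admissible, and does not increase
the number of values at any pin. So we may work over a number field.

Suppose that every pin has at most $N/M$ fibres. H\"older's inequality gives
$\psi(P,Q)\le2M^{-1/5}$. Choose nonempty $P'\subset P$ and $Q'\subset Q$
minimizing $\psi(P',Q')(|P'||Q'|)^\kappa$. This pair is $\kappa$-extremal, so
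\[
 \exp(-C_1\kappa^{-4})\le\psi(P',Q')\le2M^{-1/5}N^{2\kappa}.
\]
Taking $\kappa=(\log 2N)^{-1/5}$ gives $\log M\ll(\log 2N)^{4/5}$.
\end{proof}

The rest of the paper proves Proposition~\ref{prop:key}. Fix a $\kappa$-extremal
admissible pair $(P,Q)$ over a number field $K$. Write $\Psi=\Psi(P,Q)$ and
$\psi=\psi(P,Q)$. We may assume that $\psi$ is below a suitable absolute
constant. Put
\[
 \delta=\psi^2,\qquad \Lambda=\kappa^{-2}.
\]
Let $\mu_P,\mu_Q$ be the uniform probability measures on $P,Q$, and let
$\mu=\mu_P+\mu_Q$. Under the symbol $\E$, the points $a,b\in Q$ and $x,y\in P$
are always independent and uniform. Define two measures on arcs by
\[
 \nu_0(a,x)=\frac1{|P||Q|},\qquad \nu(a,x)=\frac{|F(a,x)|^{-1/5}}{\Psi}.
\]
Both marginals of $\nu_0$ equal $\mu$. The measure $\nu$ is a probability
measure, and the arcs of a fibre $F$ have total mass $\nu(F)=|F|^{4/5}/\Psi$.

\begin{lemma}\label{lem:ext}\leavevmode
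\begin{enumerate}
\item[(a)] Both marginals of $\nu$ are at most $2\mu$.
\item[(b)] Every line through the origin has $\mu$-mass at most $\psi$.
\item[(c)] If $U\subset P$ and $\rho=\mu_P(U)$, then
\[
 \frac\kappa2\min(\rho,1-\rho)\le
 \frac1\Psi\sum_{\substack{\text{fibres }F\subset P\\ F\not\subset U}}
 |F\cap U|^{4/5}.
\]
The same holds with $Q$ in place of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we consider only $P$.

(a) By \eqref{eq:ext}, deleting a point $x\in P$ decreases $\Psi$ by at most
$\Psi/|P|$. Since $j^{4/5}-(j-1)^{4/5}\ge\frac45j^{-1/5}$, the decrease is at
least
\[
 \sum_{F\text{ with pin }x}|F|^{4/5}+\frac45\sum_{a\in Q}|F(a,x)|^{-1/5}.
\]
The two sums, divided by $\Psi$, are the two marginals of $\nu$ at $x$.

(b) A line containing $j\ge1$ points of $P$ contains no point of $Q$. For each
pin in $Q$ these $j$ points lie in different fibres. Hence $\Psi\ge j|Q|$.

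(c) By \eqref{eq:ext},
\[
 \frac{\Psi(U,Q)+\Psi(P\setminus U,Q)-\Psi}{\Psi}
 \ge\rho^{1-\kappa}+(1-\rho)^{1-\kappa}-1\ge(2^\kappa-1)\min(\rho,1-\rho).
\]
Fibres with pin in $P$ contribute zero to the numerator. A fibre $F\subset P$
contributes $|F\cap U|^{4/5}+|F\setminus U|^{4/5}-|F|^{4/5}$. This is zero if
$F\subset U$, and at most $|F\cap U|^{4/5}$ otherwise.
\end{proof}

\section{Geometry at one place}

Let $v$ be a place of $K$, with $|\cdot|_v$ extending the usual real or $p$-adic
absolute value on $\Q$. Put $\iota_v=1$ if $v$ is archimedean and $\iota_v=0$
otherwise. We use norms of the form
\begin{equation}\label{eq:norm}
 \|z\|_v=\begin{cases}
 \max(e^{-t/2}|z_1|_v,\ e^{t/2}|z_2|_v),&\iota_v=0,\\
 (e^{-t}|z_1|_v^2+e^{t}|z_2|_v^2)^{1/2},&\iota_v=1,
 \end{cases}
\end{equation}
where $t\in\R$ and $z_1,z_2$ are coordinates in a basis of $K^2$ of determinant
$\pm1$. For nonzero vectors define
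\[
 d_v(x,y)=\frac{|\det(x,y)|_v}{\|x\|_v\|y\|_v}\in[0,1],\qquad
 \Omega_v(x,y)=-\log d_v(x,y)\in[0,\infty].
\]
At an archimedean place, the Hopf map identifies $\mathbb P^1(\mathbb C)$ with
the unit sphere $S^2$ so that $d_v(x,y)=\sin(\alpha/2)$, where $\alpha$ is the
spherical distance between the directions of $x$ and $y$.

\begin{lemma}\label{lem:cells}
For every norm \eqref{eq:norm} there is an indexed family of subsets $C$ of
$P\cup Q$, called cells, with depths $s(C)\ge0$ and a $\sigma$-finite measure
$m_v$, such that for all $x,y\in P\cup Q$:
\begin{enumerate}
\item[(C1)] $m_v\{C:x,y\in C\}=\Omega_v(x,y)$ if $x,y$ are not parallel;
\item[(C2)] $\Omega_v(x,y)\ge s(C)$ if $x,y\in C$;
\item[(C3)] $m_v\{C:x\in C,\ s(C)\le\tau\}\ll\tau+\iota_v$ for $\tau\ge0$;
\item[(C4)] for $\tau>0$, the cells with
$\{z:\Omega_v(x,z)\ge\tau\}\subset C\subset\{z:\Omega_v(x,z)>\iota_v\}$
have measure at least $c\tau-O(\iota_v)$, where $c>0$ is absolute.
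\end{enumerate}
\end{lemma}

\begin{proof}
If $\iota_v=0$, the identity $\det(x,z)y=\det(y,z)x+\det(x,y)z$ shows that $d_v$
satisfies the ultrametric inequality. The cells of depth $s>0$ are the classes
of the equivalence relation $\Omega_v\ge s$. Let $m_v$ be counting measure at
each depth, integrated against $ds$. All four properties are immediate.

If $\iota_v=1$, the cells are the traces of the caps $\{x\in S^2:x\cdot z>u\}$,
where $z\in S^2$, $u=\cos r$ and $0<r<\pi/2$. The depth is $-\log\sin r$. With
$\sigma$ the uniform probability measure on $S^2$, put
\[
 dm_v=\frac{4\,du\,d\sigma(z)}{(1-u^2)^2}=\frac{4\,dr\,d\sigma(z)}{\sin^3r}.
\]
(This is the classical Crofton measure on planes in hyperbolic $3$-space.)
Property (C2) is clear. Property (C3) holds because a cap of radius $r$ has area
$O(r^2)$. For (C4), use the caps with $2\pi e^{-\tau}\le r\le1/4$ whose centre
is within $r/2$ of $x$.

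For (C1), place $x,y$ on the equator at distance $\alpha$, and put
$k=\cos(\alpha/2)$. Under $\sigma$, the height $z_3$ is uniform on $[-1,1]$ and
independent of the longitude. The cap meets the equator in an arc of half-length
$\phi<\pi/2$, where $\cos\phi=\min(1,u/\sqrt{1-z_3^2})$. Given $z_3$, it
contains both points with probability $(2\phi-\alpha)_+/(2\pi)$. Also
$2\phi>\alpha$ exactly when $z_3^2<1-u^2/k^2$. So the measure $I(\alpha)$ in
(C1) satisfies $I(\pi)=0$ and
\[
 -I'(\alpha)=\frac2\pi\int_0^k\frac{\sqrt{1-u^2/k^2}}{(1-u^2)^2}\,du
 =\frac{2k}\pi\int_0^\infty\frac{dt}{(1+(1-k^2)t^2)^2}
 =\frac12\cot\frac\alpha2,
\]
where we substituted $u=kt/\sqrt{1+t^2}$. Thus $I(\alpha)=-\log\sin(\alpha/2)$.
\end{proof}

For a cell $C$ write $p_C=\mu_P(C)$ and $q_C=\mu_Q(C)$, so that
$\mu(C)=p_C+q_C$. Define
\begin{gather*}
 \lambda_v=\E\,\Omega_v(a,x)=\int p_Cq_C\,dm_v,\qquad
 \ell_v=\lambda_v+\iota_v,\qquad
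 \Delta_v=\int_{\mu(C)>\delta}(p_C-q_C)^2\,dm_v,\\
 \chi_v=\Omega_v(a,x)-\Omega_v(b,x)-\Omega_v(a,y)+\Omega_v(b,y),\qquad
 \Gamma_v=\E|\chi_v|.
\end{gather*}
The quantity $\chi_v$ is the logarithm of the absolute value of a cross-ratio,
and does not depend on the norm.

\begin{lemma}\label{lem:norm}
At every place the norm can be chosen so that $\ell_v\ll\Gamma_v+\Delta_v$.
\end{lemma}

\begin{proof}
Fix $b\in Q$ and $y\in P$ with $\E_{a,x}|\chi_v|\le\Gamma_v$. Use the
coordinates
\[
 z_1=\det(b,z),\qquad z_2=\det(z,y)/\det(b,y),
\]
and put $g(z)=\log|z_1/z_2|_v\in[-\infty,\infty]$. For $a\in Q$ and $x\in P$ we
have $a_2x_1\ne0$. With $\zeta=a_1x_2/(a_2x_1)$,
\[
 \chi_v=\log\Bigl|\frac{a_2x_1}{\det(a,x)}\Bigr|_v=-\log|1-\zeta|_v,\qquad
 \log|\zeta|_v=g(a)-g(x).
\]
The triangle inequality gives $\E(g(a)-g(x))_+\le\Gamma_v+\iota_v$. Choose
quartiles $t,t'$ with
\[
 \mu_P(g\le t)\ge\tfrac14,\quad \mu_P(g\ge t)\ge\tfrac34,\qquad
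 \mu_Q(g\ge t')\ge\tfrac14,\quad \mu_Q(g\le t')\ge\tfrac34 .
\]
They are finite by Lemma~\ref{lem:ext}(b). Use this $t$ in \eqref{eq:norm}. Then
\[
 \Omega_v(a,x)\le\chi_v+(g(a)-t)_++(t-g(x))_++\iota_v .
\]
By independence, $\E(g(a)-t)_+$ and $\E(t'-g(x))_+$ are each at most
$4\E(g(a)-g(x))_+$. Hence $\lambda_v\ll\Gamma_v+\iota_v+(t-t')_+$.

Suppose that $\tau=t-t'>0$. Directly from \eqref{eq:norm},
\[
 (t-g(z))_+\le\Omega_v(b,z)\le(t-g(z))_++\iota_v .
\]
So the cells given by (C4) at the point $b$ contain $\{g\le t'\}$ and miss
$\{g\ge t\}$. They have $q_C\ge3/4$ and $p_C\le1/4$, whence
$\tau\ll\Delta_v+\iota_v$. In all cases, therefore,
\begin{equation}\label{eq:almost}
 \lambda_v\ll\Gamma_v+\Delta_v+\iota_v .
\end{equation}

It remains to show that $\Gamma_v+\Delta_v\gg1$ when $v$ is archimedean and
$\psi$ is small enough. Otherwise there is a sequence of configurations and
archimedean places along which $\psi$, $\Gamma_v$ and $\Delta_v$ tend to zero.
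By \eqref{eq:almost}, $\lambda_v$ stays bounded. Pass to a subsequence on which
the images of $\mu_P,\mu_Q$ on $S^2$ converge weakly to $\pi_P,\pi_Q$.

Almost every cap has boundary of measure zero for both limits. Since
$\delta\to0$, Fatou's lemma shows that $\pi_P$ and $\pi_Q$ agree on almost every
cap. Using the caps centred at $z$ and at $-z$, we see that their images under
$x\mapsto x\cdot z$ agree for almost every $z$. So their Fourier transforms on
$\R^3$ agree, and $\pi_P=\pi_Q$.

Write $d=\sin(\alpha/2)$ for the metric on $S^2$. As $\lambda_v$ is bounded and
$-\log d$ is lower semicontinuous, $\pi_P$ is not a point mass. On the other
hand,
\[
 |d(a,x)d(b,y)-d(a,y)d(b,x)|\le|\chi_v|.
\]
The left side is continuous, so it vanishes whenever all four points lie in the
support of $\pi_P$. Taking $x=a\ne b=y$ gives a contradiction.
\end{proof}

From now on we use the norms of Lemma~\ref{lem:norm}.

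\section{The product formula}

Let $\Sigma$ be the finite set consisting of the archimedean places and the
places at which some nonzero determinant of two points of $P\cup Q$ is not a
unit. Put $n_v=[K_v:\Q_v]/[K:\Q]$. \emph{Dropping the subscript $v$ from a
quantity means summing it over $\Sigma$ with the weights $n_v$.} Thus
$\lambda=\sum_v n_v\lambda_v$. The archimedean weights sum to one, so
$\ell=\lambda+1$.

Put $S(x)=\sum_{v\in\Sigma}n_v\log\|x\|_v$. The product formula for $\det(x,y)$
gives
\begin{equation}\label{eq:product}
 \Omega(x,y)=S(x)+S(y)\qquad\text{for nonparallel }x,y\in P\cup Q .
\end{equation}
In particular $\lambda=\int S\,d\mu$. Put $\lambda'_v=\int\Omega_v\,d\nu$. We
claim that
\begin{equation}\label{eq:S}
 \int|S|\,d\mu\le2\lambda,\qquad \lambda'\le8\lambda .
\end{equation}
The first bound is clear if $S\ge0$. Otherwise let $S(x_0)=-s<0$ be the minimum
of $S$. Since $\Omega\ge0$, every point not parallel to $x_0$ has $S\ge s$. By
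Lemma~\ref{lem:ext}(b), $\int S_-\,d\mu\le\psi s$ and $\lambda\ge(2-2\psi)s$,
which gives the first bound. The second follows from the first,
\eqref{eq:product} and Lemma~\ref{lem:ext}(a).

For a cell $C$, define its density in a fibre and its mean discrepancy by
\[
 f_C(a,x)=\frac{|F(a,x)\cap C|}{|F(a,x)|},\qquad D(C)=\E|f_C(a,x)-p_C| .
\]
Put
\[
 V_v=\int_{\mu(C)>\delta}D(C)^2\,dm_v,\qquad
 \lambda_v(\eta)=\int_{\mu(C)\le\eta}p_Cq_C\,dm_v .
\]

\begin{lemma}\label{lem:var}
We have $V+\Delta\ll\lambda(\delta)+\psi^{2/5}\lambda$. In particular,
\begin{equation}\label{eq:sq}
 \sum_vn_v\int_{\mu(C)>\delta}\mu(C)^2\,dm_v\le\Delta+4\lambda\ll\lambda .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ext}(a), for each $x\in P\cup Q$ the average of
$|F(a,x)|^{-1/5}$ over pins $a$ on the opposite side is at most $2\psi$. So the
average of $|F(a,x)|^{-1}$ is also at most $2\psi$. By Markov's inequality, the
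proportion of pins with $|F(a,x)|<\psi^{-3}$ is at most $\theta:=2\psi^{2/5}$.

Writing $F=F(a,x)$, define
\[
 J(C)=\int\frac1{|F|}\sum_{x'\in F\setminus\{x\}}\one_C(x)\one_C(x')\,
 d\nu_0(a,x)\ge0 .
\]
Distinct points of a fibre are not parallel. So (C1), \eqref{eq:product} and
\eqref{eq:S} give
\begin{equation}\label{eq:J}
 \sum_vn_v\int J(C)\,dm_v=2\int S(x)\Bigl(1-\frac1{|F|}\Bigr)d\nu_0
 \le(2+8\psi)\lambda .
\end{equation}

Let $\tilde f_C$ equal $f_C$ on fibres of size at least $\psi^{-3}$, and zero on
the others. Discarding the other fibres from $J(C)$ gives
\[
 J(C)\ge\int\tilde f_C^{\,2}\,d\nu_0-\psi^3\mu(C).
\]
We have $\E\tilde f_C\ge(1-\theta)p_C$. So the arcs with $x\in P$ contribute
\[
 \E\tilde f_C^{\,2}\ge\E(\tilde f_C-p_C)^2+(1-2\theta)p_C^2
\]
to the integral. Likewise the arcs with $x\in Q$ contribute at least
$(1-2\theta)q_C^2$. Since $\E|f_C-\tilde f_C|=\E(p_C-\tilde f_C)$, we also have
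$D(C)\le2\E|\tilde f_C-p_C|$. If $\mu(C)>\delta$, then
$\psi^3\mu(C)\le\theta\mu(C)^2$, and therefore
\begin{align*}
 J(C)&\ge\tfrac14D(C)^2+p_C^2+q_C^2-3\theta(p_C+q_C)^2\\
 &=\tfrac14D(C)^2+(1-3\theta)(p_C-q_C)^2+(2-12\theta)p_Cq_C .
\end{align*}
All three terms are nonnegative. Integrate over these cells and compare with
\eqref{eq:J}:
\[
 \tfrac14V+(1-3\theta)\Delta+(2-12\theta)(\lambda-\lambda(\delta))
 \le(2+8\psi)\lambda .\qedhere
\]
\end{proof}

\section{Lengths and small cells}

For $x\in P\cup Q$, let $H_v(x)$ be $-\log\|x\|_v$ plus a constant depending
only on $v$ and on the side of $x$. Choose the two constants so that $0$ is a
median of $H_v$ on each side. For an arc $(a,x)$ put
\[
 Z_v(a,x)=H_v(x)+\Omega_v(a,x)\ge H_v(x).
\]
Up to the chosen constant, $Z_v(a,x)$ equals $\log\|a\|_v-\log|\det(a,x)|_v$.
Hence \emph{$Z_v$ is constant on every fibre}.

\begin{lemma}\label{lem:spread}
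At every place,
\begin{align}
 \int(H_v)_+\,d\mu&\ll\Lambda\lambda'_v,\label{eq:up}\\
 \int_0^\infty\mu(H_v<-t)^{5/4}\,dt&\ll\Lambda\lambda'_v,\label{eq:down}\\
 \int(H_v)_-\,d\mu&\ll\Lambda\psi^{-1}\lambda_v.\label{eq:crude}
\end{align}
\end{lemma}

\begin{proof}
By symmetry it suffices to prove these bounds with $\mu_P$ in place of $\mu$.
Let $\beta(t)$ and $\beta_0(t)$ be the masses, under $\nu$ and $\nu_0$, of the
set of arcs with $H_v(x)\le t<Z_v(a,x)$. Then
\[
 \int_\R\beta(t)\,dt=\lambda_v',\qquad\int_\R\beta_0(t)\,dt=2\lambda_v .
\]
Apply Lemma~\ref{lem:ext}(c) to $U=\{x\in P:H_v(x)\le t\}$, with
$\rho=\mu_P(U)$. A fibre in $P$ that is not contained in $U$ has $Z_v>t$. Hence
\begin{equation}\label{eq:iso}
 \frac\kappa2\min(\rho,1-\rho)\le
 \sum_{F\subset P:\ Z_v>t}\nu(F)\Bigl(\frac{|F\cap U|}{|F|}\Bigr)^{4/5}.
\end{equation}
Over these fibres, $\sum\nu(F)|F\cap U|/|F|\le\beta(t)$. By
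Lemma~\ref{lem:ext}(a), $\sum\nu(F)\le\beta(t)+2(1-\rho)$. So H\"older's
inequality bounds the right side of \eqref{eq:iso} by
\[
 \beta(t)^{4/5}\min\bigl(1,\ \beta(t)+2(1-\rho)\bigr)^{1/5}.
\]
Since $|F\cap U|^{4/5}\le|F\cap U|$, that right side is also at most
$\beta_0(t)/\psi$.

If $t\ge0$, then $1-\rho\le1/2$, and we obtain $1-\rho\ll\kappa^{-5/4}\beta(t)$.
If $t<0$, then $\rho\le1/2$, and we obtain both
$\rho^{5/4}\ll\kappa^{-5/4}\beta(t)$ and $\rho\ll\beta_0(t)/(\kappa\psi)$.
Integrating in $t$ proves the three bounds.
\end{proof}

\begin{lemma}\label{lem:small}
For $\delta\le\eta\le1$ we have $\lambda(\eta)\ll\Lambda\eta^{2\kappa}\ell$.
Consequently $V+\Delta\ll\Lambda\delta^{2\kappa}\ell$.
\end{lemma}

\begin{proof}
Split each cell at $v$ into $C^-=\{x\in C:H_v(x)<-s(C)/2\}$ and
$C^+=C\setminus C^-$. Then
\begin{equation}\label{eq:split}
 p_Cq_C\le\mu_P(C^+)\mu_Q(C^+)+\mu(C^-)\mu(C).
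\end{equation}
We integrate each term over the cells with $\mu(C)\le\eta$ and sum over places.

\emph{The first term.} Since $\mu_P(C^+)\mu_Q(C^+)\le\eta^2$, extremality
\eqref{eq:ext} gives
\[
 \mu_P(C^+)\mu_Q(C^+)\le\eta^{2\kappa}\,\frac{\Psi(P\cap C^+,Q\cap C^+)}{\Psi}.
\]
Each fibre of the restricted pair is a nonempty set $F\cap C^+$, where $F$ is an
original fibre with pin in $C^+$. By (C2) and the definition of $C^+$, such a
fibre $F$ has $Z_v\ge s(C)/2$. Therefore
\[
 \mu_P(C^+)\mu_Q(C^+)\le
 \eta^{2\kappa}\,\nu\{(a,x):a\in C,\ s(C)\le2Z_v(a,x)\}.
\]
By (C3), Lemma~\ref{lem:ext}(a) and \eqref{eq:up}, the integral of the right
side over all cells is
\[
 \ll\eta^{2\kappa}\int\bigl((Z_v)_++\iota_v\bigr)d\nu
 \ll\eta^{2\kappa}(\Lambda\lambda'_v+\iota_v).
\]
By \eqref{eq:S}, the sum over places is $O(\Lambda\eta^{2\kappa}\ell)$.

\emph{The second term.} By (C3), for every point $x$,
\begin{equation}\label{eq:low}
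 m_v\{C:x\in C^-\}\ll H_v(x)_-+\iota_v .
\end{equation}
By \eqref{eq:low} and \eqref{eq:crude}, the cells with $\mu(C)\le\delta$
contribute in total
$\ll\delta(\Lambda\psi^{-1}\lambda+1)\ll\Lambda\delta^{1/2}\ell$.

Now let $\gamma=2^{-j}\eta$ with $j\ge0$, and consider the cells with
$\max(\delta,\gamma/2)<\mu(C)\le\gamma$. Let $T_v$ be the least $t\ge0$ with
$\mu(H_v<-t)\le\gamma^2$. The points with $H_v<-T_v$ contribute at most
$\gamma^2\mu(C)\le2\gamma\mu(C)^2$ to $\mu(C^-)\mu(C)$. By \eqref{eq:sq}, their
total contribution is $O(\gamma\lambda)$. By \eqref{eq:low}, the contribution of
the other points at the place $v$ is
\[
 \ll\gamma\iota_v+\gamma\int_0^{T_v}\mu(H_v<-t)\,dt
 \le\gamma\iota_v+\gamma^{1/2}\int_0^{T_v}\mu(H_v<-t)^{5/4}\,dt .
\]
By \eqref{eq:down} and \eqref{eq:S}, this sums to $O(\Lambda\gamma^{1/2}\ell)$.
Summing over $j$, the second term of \eqref{eq:split} contributes
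$O(\Lambda\eta^{1/2}\ell)$ in all. As $2\kappa\le1/2$, the first assertion
follows.

The second assertion follows from Lemma~\ref{lem:var}, because
$\psi^{2/5}\le\psi^{4\kappa}=\delta^{2\kappa}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}

Let $\eps\in(0,1)$ be a small absolute constant, to be fixed at the end. The
implied constants in $\ll$ below do not depend on $\eps$. Define successively
\[
 \eta_1=(\eps/\Lambda)^{1/(2\kappa)},\quad
 w=\Lambda(\eps\eta_1^2)^{-5/4},\quad
 \eps_2=\eps^2/w,\quad
 \eta_2=(\eps_2/\Lambda)^{1/(2\kappa)},\quad
 \eps_3=(\eps_2\eta_2)^2 .
\]
We will show that
\begin{equation}\label{eq:goal}
 \Lambda\delta^{2\kappa}>\eps_3 .
\end{equation}
This suffices. Indeed, $\log(1/\eta_1)$ and $\log(1/\eps_2)$ are
$O_\eps(\kappa^{-1}\log(1/\kappa))$, so $\log(1/\eta_2)$ and $\log(1/\eps_3)$
are $O_\eps(\kappa^{-2}\log(1/\kappa))$. Thus \eqref{eq:goal} gives
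$\log(1/\psi)=O_\eps(\kappa^{-3}\log(1/\kappa))=O_\eps(\kappa^{-4})$.

Suppose that \eqref{eq:goal} fails. Then $\delta\le\eta_2\le\eta_1\le1$.

\subsection*{Step 1: choosing a place}
By \eqref{eq:S} and Lemma~\ref{lem:small},
\[
 \lambda'+\frac{\lambda(\eta_1)}{\eps}+\frac{\lambda(\eta_2)}{\eps_2}
 +\frac{V+\Delta}{\eps_3}\ll\ell .
\]
Both sides are weighted sums of nonnegative local terms, and $\ell\ge1$. So
there is a place $v$ with $\ell_v>0$ and
\begin{equation}\label{eq:place}
 \lambda_v'\ll\ell_v,\qquad
 \lambda_v(\eta_1)\ll\eps\ell_v,\qquad
 \lambda_v(\eta_2)\ll\eps_2\ell_v,\qquad
 V_v+\Delta_v\ll\eps_3\ell_v .
\end{equation}
Fix this place. For $i=1,2$,
\begin{equation}\label{eq:popular}
 m_v\{C:\mu(C)>\eta_i\}\le\eta_i^{-2}(\Delta_v+4\lambda_v)\ll\eta_i^{-2}\ell_v .
\end{equation}

For $a,b\in Q$ and $x\in P$ put
\[
 h(a,b)=\E_x\bigl(\Omega_v(a,x)-\Omega_v(b,x)\bigr),\qquad
 \xi=\Omega_v(a,x)-\Omega_v(b,x)-h(a,b).
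\]
Since $\chi_v=\xi(a,b,x)-\xi(a,b,y)$, we have $\Gamma_v\le2\E|\xi|$. We will
show that $\E|\xi|\ll\eps\ell_v$. Define the truncations
\[
 \xi_i=\int_{\mu(C)>\eta_i}\bigl(\one_C(a)-\one_C(b)\bigr)
 \bigl(\one_C(x)-p_C\bigr)\,dm_v\qquad(i=1,2).
\]
By (C1), the same integral over all cells equals $\xi$. Hence
\begin{equation}\label{eq:trunc}
 \E|\xi-\xi_i|\le4\lambda_v(\eta_i),\qquad|\xi_i|\ll\eta_i^{-2}\ell_v .
\end{equation}

\subsection*{Step 2: comparing two pins}
The term $H_v(x)$ cancels in the difference of two values of $Z_v$, so
\[
 \xi=Z_v(a,x)-\bigl(Z_v(b,x)+h(a,b)\bigr).
\]
Put $W=w\ell_v$ and $\Phi(t)=\max(-3W,\min(t,3W))$, and define
\[
 Y=\Phi\bigl(Z_v(a,x)\bigr)-\Phi\bigl(Z_v(b,x)+h(a,b)\bigr).
\]
Then $|Y|\le6W$. Since $\Phi$ is nondecreasing and $1$-Lipschitz, $Y^2\le Y\xi$.

Fix $a$ and $b$. As a function of $x$, the first term of $Y$ is constant on the
fibres with pin $a$, and the second is constant on the fibres with pin $b$.
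Averaging each term over its own fibres gives, for every cell $C$,
\[
 \bigl|\E_x\,Y(\one_C(x)-p_C)\bigr|
 \le3W\bigl(\E_x|f_C(a,x)-p_C|+\E_x|f_C(b,x)-p_C|\bigr).
\]
By Cauchy--Schwarz, \eqref{eq:popular} and \eqref{eq:place}, it follows that
\[
 |\E\,Y\xi_2|\le6W\int_{\mu(C)>\eta_2}D(C)\,dm_v
 \ll W(\eta_2^{-2}\ell_vV_v)^{1/2}\ll W\eps_2\ell_v .
\]
By \eqref{eq:trunc} and \eqref{eq:place}, also
$\E|Y(\xi-\xi_2)|\ll W\eps_2\ell_v$. Therefore
\begin{equation}\label{eq:Y}
 \E Y^2\le\E\,Y\xi\ll W\eps_2\ell_v=\eps^2\ell_v^2 .
\end{equation}

\subsection*{Step 3: removing the cutoff}
Let $G$ be the event that $|H_v(x)|$, $\Omega_v(a,x)$, $\Omega_v(b,x)$ and
$|h(a,b)|$ are all at most $W$. On $G$ we have $Y=\xi$. Each of the last three
quantities has mean at most $2\lambda_v$, so exceeds $W$ with probability
$O(1/w)$. By \eqref{eq:up}, \eqref{eq:down} and \eqref{eq:place},
\[
 \mu(H_v>W)\ll\Lambda/w,\qquad\mu(H_v<-W)\ll(\Lambda/w)^{4/5}.
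\]
So the complement $G^c$ has probability $\ll(\Lambda/w)^{4/5}=\eps\eta_1^2$.
Combining this with \eqref{eq:Y}, \eqref{eq:trunc} and \eqref{eq:place},
\[
 \E|\xi|\le\E|Y|+\E\bigl(|\xi_1|\one_{G^c}\bigr)+\E|\xi-\xi_1|\ll\eps\ell_v .
\]

Thus $\Gamma_v\ll\eps\ell_v$. Also $\Delta_v\ll\eps\ell_v$ by \eqref{eq:place}.
Lemma~\ref{lem:norm} now gives $\ell_v\ll\eps\ell_v$. Since $\ell_v>0$, this is
a contradiction when $\eps$ is a sufficiently small absolute constant. This
proves \eqref{eq:goal}, and with it Proposition~\ref{prop:key} and
Theorem~\ref{thm:main}. \qed

\end{document}
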